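\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}_{p}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\codim}{codim}

\title{Projective manifolds with prescribed torsion via cyclic quotients}
\author{Claude}
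\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which sequences of finite abelian groups occur as the torsion of the integral cohomology of a complex projective manifold of dimension $n$. For $n\leq 7$, we prove that the only restrictions are those valid for all closed oriented manifolds of real dimension $2n$: there is no torsion in degrees $0$ and $1$, and Poincar\'e duality holds. We obtain the same answer in every dimension when all the primes involved are at least $(n-1)/2$. The manifolds are smooth quotients by cyclic groups. As an application, we construct projective manifolds whose torsion lies in a single prescribed pair of dual degrees.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
Let $X$ be a connected complex projective manifold of dimension $n$. We set $T^k(X):=\tors H^k(X,\Z)$. The universal coefficient theorem and Poincar\'e duality give:
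\begin{equation}\label{duality}
T^0(X)=T^1(X)=0,\qquad T^k(X)\simeq T^{2n+1-k}(X).
\end{equation}
So all the torsion of $H^*(X,\Z)$ is determined by $T^2(X),\ldots,T^n(X)$. The ranks of the cohomology groups satisfy further conditions, which come from the Hodge decomposition and the hard Lefschetz theorem. This leads to two questions about the torsion.
\begin{itemize}
\item[(i)]
Which sequences $(A_2,\ldots,A_n)$ of finite abelian groups are of the form $(T^2(X),\ldots,T^n(X))$?
\item[(ii)]
In particular, does torsion in one degree force torsion in degrees closer to the middle, as an analogue of the hard Lefschetz theorem would predict?
\end{itemize}
Question (i) is the \emph{construction problem} for the torsion. We refer to \cite{Simpson} for construction problems in K\"ahler geometry. The one for Hodge numbers has been studied by Kotschick and Schreieder \cite{KS} and by Schreieder \cite{Schreieder}, and it has been solved modulo any integer by Paulsen and Schreieder \cite{PS}.

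The classical source of torsion is the Godeaux--Serre construction \cite{Serre}. As shown by Atiyah and Hirzebruch \cite{AH}, it attaches to a finite group $\Pi$ a projective $n$-fold $X$ which approximates $B\Pi\times\C\Pj^\infty$. Hence:
\begin{equation}\label{GS}
T^k(X)\simeq\bigoplus_{0\leq i<k/2}H^{k-2i}(\Pi,\Z),\qquad k\leq n.
\end{equation}
This answers (i) for surfaces. Taking a product with $\Pj^1$, one also sees that $T^3$ of a threefold is arbitrary; see \cite{Verjovsky} for a recent account. Much of the later work on torsion concerns special classes of varieties, such as the unirational examples of Artin and Mumford \cite{AM} and the Fano examples of Ottem and Rennemo \cite{OR}.

Thus it is easy to create torsion. The difficulty in (i) is to create it \emph{only where it is wanted}. In (\ref{GS}), the group $T^k(X)$ is a direct summand of $T^{k+2}(X)$ whenever $k+2\leq n$. Products and projective bundles copy the torsion into further degrees in the same way, and a blow-up along a centre of codimension $c$ inserts the torsion of the centre $c-1$ times. To our knowledge, question (i) has not been answered in any dimension $n\geq4$.

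In this paper we answer it for $n\leq 7$, and in every dimension away from the small primes.

\subsection{The main results}
For a prime number $p$, we set:
$$\nu(p):=\max(7,\,2p+1).$$

\subsubsection*{Prescribing the torsion}
\begin{thm}\label{main}
Let $n\geq2$ and let $A_2,\ldots,A_n$ be finite abelian groups. There exists a connected complex projective manifold $X$ of dimension $n$ such that:
\begin{itemize}
\item[(i)]
for every prime $p$ and all $2\leq k\leq\min(n,\nu(p))$, the $p$-primary parts of $T^k(X)$ and $A_k$ are isomorphic,
\item[(ii)]
$H^*(X,\Z)$ has no $p$-torsion if $p$ divides the order of none of the $A_k$,
\item[(iii)]
$X$ is simply connected if $A_2=0$.
\end{itemize}
\end{thm}

\subsubsection*{The construction problem}
The two following statements are special cases of Theorem \ref{main}.
\begin{cor}\label{seven}
Let $2\leq n\leq 7$. For arbitrary finite abelian groups $A_2,\ldots,A_n$, there exists a projective $n$-fold $X$ with $T^k(X)\simeq A_k$ for all $2\leq k\leq n$.
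\end{cor}
\begin{cor}\label{large}
Let $n\geq2$ and let $A_2,\ldots,A_n$ be finite abelian groups whose orders have no prime factor smaller than $(n-1)/2$. There exists a projective $n$-fold $X$ with $T^k(X)\simeq A_k$ for all $2\leq k\leq n$.
\end{cor}
In these cases, (\ref{duality}) is therefore the complete list of restrictions. In particular, question (ii) has a negative answer in every dimension (see Corollary \ref{single}).

We do not solve (i) in full generality. When $n\geq8$ and $p<(n-1)/2$, we prescribe the $p$-primary torsion only up to degree $\nu(p)$. The first cases left open are $n=8$ with $p=2$ or $3$. The origin of this bound is discussed in Section \ref{remaining}.

\subsection{Organization of the paper}
In Section \ref{marked}, we introduce marked $G$-manifolds and their invariants $\tau^k$, and we compute these invariants for cyclic covers and blow-ups. In Section \ref{raising}, we show how to increase the dimension without changing them. In Section \ref{quotients}, we realize them as the torsion of a smooth quotient (Theorem \ref{realization}). In Section \ref{adding}, we add torsion in a given degree and we prove Theorem \ref{main}. Section \ref{applications} contains the applications.

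\subsection{Notation and conventions}\label{notation}
\begin{itemize}
\item[(i)]
All varieties are over $\C$. Cohomology is singular cohomology, with coefficients in $\Z$ unless stated otherwise. The projective bundle $\Pj(N)$ parametrizes the lines in $N$.
\item[(ii)]
$G=\left\langle g\right\rangle$ is a cyclic group of order $m\geq2$, and $\zeta:=e^{2\pi i/m}$. Actions are algebraic, and they need not be faithful.
\item[(iii)]
For a $G$-space $Z$, we write $Z_G:=EG\times_GZ$ and $H^*_G(Z):=H^*(Z_G)$. We fix a generator $t$ of $H^2(BG)$. If $G$ acts trivially on $S$ and $H^*(S)$ is free of finite rank, then $H^*_G(S)=H^*(S)[t]/(mt)$.
\item[(iv)]
For an abelian group $A$, we set $A_{(p)}:=A\otimes\Z_{(p)}$.
\item[(v)]
For finite abelian groups $A$ and $B$, we write $A\approx_kB$ if $A_{(p)}\simeq B_{(p)}$ for every prime $p$ such that $k\leq\nu(p)$. Note that $A\approx_kB$ implies $A\approx_lB$ for all $l\geq k$. For $k\leq7$, the relation $\approx_k$ is isomorphism.
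\end{itemize}

\subsection{Reminder on three standard results}\label{reminder}
The first one is the Lefschetz theorem for varieties which need not be compact.
\begin{thm}[{\cite[Part II, Section 1.2]{GM}}]\label{lefschetz}
Let $W$ be a smooth connected variety and $W\rightarrow\Pj^M$ a morphism with finite fibres. Let $W_L$ be the preimage of a general linear subspace $L$, and assume that $\delta:=\dim W-\codim L\geq1$. Then $\pi_i(W_L)\rightarrow\pi_i(W)$ is bijective for $i<\delta$ and surjective for $i=\delta$.
\end{thm}
Here $W_L$ is smooth of dimension $\delta$ by Bertini's theorem. Since $\tors H^k\simeq\tors H_{k-1}$, we obtain:
\begin{equation}\label{leftors}
\tors H^k(W_L)\simeq\tors H^k(W),\qquad k\leq\delta.
\end{equation}

The second one is the projective bundle formula. Let $N$ be a $G$-vector bundle on a $G$-variety $T$, of rank at least $r$ on every component. Let $e\in H^2_G(\Pj(N))$ be the equivariant first Chern class of $\mathcal{O}(-1)$. Then:
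\begin{equation}\label{bundle}
H^k_G(\Pj(N))=\bigoplus_{i\geq0}e^i\cdot H_G^{k-2i}(T),\qquad k\leq 2r-2.
\end{equation}

The third one is a special case of Armstrong's theorem \cite{Armstrong}: the quotient of a simply connected manifold by a finite group which has a fixed point is simply connected.

\subsection{Main idea and sketch of the proof of Theorem \ref{main}}
To simplify, we assume here that $n\leq7$.

\subsubsection{Torsion which is invisible on fixed points}
We work with a projective $G$-manifold $Z$ and a submanifold $S\subset Z^G$, both with torsion-free cohomology. We denote by $\tau^k(Z,S)$ the group of torsion classes of $H^k_G(Z)$ which vanish on $S$. If $Z\rightarrow Z/G$ is a cyclic cover whose ramification divisor is $S$, then $\tau^k(Z,S)=T^k(Z/G)$.

\subsubsection{A substitute for $\C\Pj^\infty$}
The unwanted summands in (\ref{GS}) are products with powers of the hyperplane class. We replace the projective space by a $G$-manifold $F$ whose cohomology in low positive degrees is free over $\Z[G]$. The corresponding equivariant classes are transfers, so they contribute no torsion. Hence $Z\times F^r$ has the same invariants as $Z$ in low degrees, while its dimension is as large as we wish.

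\subsubsection{Toric blow-up and Poincar\'e duality}
A weighted blow-up of $Z\times F^r$ turns $S$ into a ramification divisor. A general linear section of the quotient is then a manifold $X$, of any given dimension $d\leq n$, with $T^k(X)=\tau^k(Z,S)$ for $k\leq d$. The key point is that the cyclic cover $Y\rightarrow X$ and its ramification divisor $D$ again have torsion-free cohomology. So we can start again from $(Y,D)$. By Poincar\'e duality on $X$, the new pair satisfies:
$$\tau^{d+1}(Y,D)\simeq\tau^d(Y,D).$$
Thus a vanishing in degree $d$ \emph{erases} whatever torsion there was in degree $d+1$.

\subsubsection{Conclusion}
Suppose that the invariants of a pair begin with $(A_2,\ldots,A_k,0)$. The previous step gives $(A_2,\ldots,A_k,0,0)$. We then add $A_{k+1}$ in degree $k+1$ and nothing in degree $k+2$, without caring about higher degrees. This gives $(A_2,\ldots,A_{k+1},0)$, and we continue by induction.

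\medskip
Three of these tools come from earlier work. Cutting a quotient by a linear subspace which avoids its bad locus is the method of Godeaux and Serre; it is also used in \cite{Schreieder}. Applying Poincar\'e duality to a toric blow-up of a cyclic quotient, in order to control equivariant cohomology, is a technique of Menet \cite{Menet}, who treats groups of prime order with isolated fixed points. Adjusting invariants one after another by blowing up subvarieties of exceptional divisors is done for Hodge numbers in \cite{PS}.

\section{Invariants of a marked $G$-manifold}\label{marked}
\subsection{Definition}
\begin{defi}
Let $S\rightarrow Z$ be a morphism of $G$-varieties. We define:
$$\tau^k(Z,S):=\Ker\left(\tors H^k_G(Z)\rightarrow H^k_G(S)\right).$$
\end{defi}
\begin{defi}
A \emph{marked $G$-manifold} is a pair $(Z,S)$ such that:
\begin{itemize}
\item[(i)]
$Z$ is a connected projective manifold with an action of $G$,
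\item[(ii)]
$S$ is a non-empty smooth closed subvariety of $Z^G$, possibly with several components of different dimensions,
\item[(iii)]
$H^*(Z)$ and $H^*(S)$ are torsion-free.
\end{itemize}
\end{defi}
The groups $\tau^0$ and $\tau^1$ always vanish. All the invariants of the marked $G$-manifold $(\pt,\pt)$ vanish.
\begin{rmk}\label{killed}
If $(Z,S)$ is marked, then a torsion class of $H^k_G(Z)$ has zero image in $H^k(Z)$. Applying the transfer, we see that $\tau^k(Z,S)$ is killed by $m$.
\end{rmk}

\subsection{Cyclic covers}
\begin{prop}\label{cover}
Let $Y$ be a smooth quasi-projective $G$-variety and $D\subset Y^G$ a smooth divisor of $Y$. Assume that $G$ acts freely on $Y\smallsetminus D$ and that $H^*(D)$ is torsion-free. Then $X:=Y/G$ is smooth, and for all $k$:
\begin{itemize}
\item[(i)]
the sequence $0\rightarrow H^k(X)\rightarrow H^k_G(Y)\rightarrow H^k_G(D)/H^k(D)\rightarrow0$ is exact,
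\item[(ii)]
$\tors H^k(X)\simeq\tau^k(Y,D)$.
\end{itemize}
\end{prop}
\begin{proof}
The group $G$ acts on the normal bundle of each component of $D$ through a faithful character. So near $D$, the quotient map raises one coordinate to the power $m$, and $X$ is smooth.

Since the action is free outside $D$, we have $H^*(X,D)\simeq H^*_G(Y,D)$. The long exact sequences of the two pairs therefore give a Mayer--Vietoris sequence:
$$\cdots\rightarrow H^k(X)\rightarrow H^k_G(Y)\oplus H^k(D)\xrightarrow{\ \rho\ }H^k_G(D)\rightarrow H^{k+1}(X)\rightarrow\cdots.$$
We claim that $\rho$ is surjective. Let $i:D'\hookrightarrow Y$ be a component of $D$. The equivariant Chern class of its normal bundle is $c+at$, with $c\in H^2(D')$ and $a$ prime to $m$. We show by induction on $j$ that $H^*(D')t^j$ lies in the image of $\rho$. This is clear for $j=0$. For $j\geq1$ and $y\in H^*(D')$, we have:
$$i_*(yt^{j-1})_{|D}=cyt^{j-1}+ayt^j.$$
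Hence $ayt^j$ is in the image. Since $myt^j=0$, so is $yt^j$. This proves the claim, and (i) follows.

By (i), $H^k(X)$ is the group of classes of $H^k_G(Y)$ whose restriction to $D$ lies in $H^k(D)$. As $H^k(D)$ is torsion-free, a torsion class has this property if and only if its restriction is zero. This proves (ii).
\end{proof}

\subsection{Blow-ups}
The next lemma will be applied to ordinary blow-ups and to weighted ones.
\begin{lemma}\label{gysin}
Let $\beta:\widetilde{V}\rightarrow V$ be an equivariant morphism of smooth $G$-varieties and $i:E\hookrightarrow\widetilde{V}$ a smooth $G$-stable divisor. Assume that $\beta$ restricts to an isomorphism $\widetilde{V}\smallsetminus E\simeq V\smallsetminus\Sigma$, where $\Sigma$ is closed of codimension at least $r$. Then for all $k\leq2r-2$, the map
$$H^k_G(V)\oplus H^{k-2}_G(E)\rightarrow H^k_G(\widetilde{V}),\qquad(x,y)\mapsto\beta^*x+i_*y$$
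is an isomorphism. The same holds in ordinary cohomology.
\end{lemma}
\begin{proof}
We have $H^j(V,V\smallsetminus\Sigma)=0$ for $j<2r$, hence also $H^j_G(V,V\smallsetminus\Sigma)=0$ for $j<2r$. So for $k\leq2r-2$, the composition
$$H^k_G(V)\xrightarrow{\ \beta^*\ }H^k_G(\widetilde{V})\rightarrow H^k_G(\widetilde{V}\smallsetminus E)$$
is an isomorphism. In these degrees, the Gysin sequence of $E$ thus breaks into short exact sequences, which are split by $\beta^*$. The proof in ordinary cohomology is identical.
\end{proof}
\begin{prop}\label{blowup}
Let $(Z,S)$ and $(Y,T)$ be marked $G$-manifolds, where $Y$ is a $G$-stable submanifold of $Z$ disjoint from $S$. Let $N'$ be a subbundle of $N_{Y/Z}|_T$ on which $G$ acts trivially, of rank at least $r\geq2$ on every component of $T$. Let $\beta:\widetilde{Z}\rightarrow Z$ be the blow-up along $Y$ and $\widetilde{S}:=S\sqcup\Pj(N')$. Then $(\widetilde{Z},\widetilde{S})$ is marked, and for all $k\leq2r-2$:
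$$\tau^k(\widetilde{Z},\widetilde{S})\simeq\tau^k(Z,S\sqcup T)\oplus\bigoplus_{j\geq1}\tau^{k-2j}(Y,T),$$
where the first summand is embedded by $\beta^*$.
\end{prop}
\begin{proof}
The pair is marked by the usual formulas for the cohomology of a blow-up and of a projective bundle. The codimension of $Y$ is at least $r$. The exceptional divisor is $\Pj(N_{Y/Z})$, with normal bundle $\mathcal{O}(-1)$. By Lemma \ref{gysin} and (\ref{bundle}), every class of $H^k_G(\widetilde{Z})$ has a unique expression
$$\beta^*x+i_*\Big(\sum_{j\geq1}e^{j-1}y_j\Big),\qquad x\in H^k_G(Z),\quad y_j\in H^{k-2j}_G(Y).$$
It is a torsion class if and only if $x$ and all the $y_j$ are. Its restriction to $S$ is $x_{|S}$, and its restriction to $\Pj(N')$ is $x_{|T}+\sum_je^j\,y_{j|T}$. By (\ref{bundle}) for $N'$, the latter is zero if and only if $x$ and all the $y_j$ vanish on $T$.
\end{proof}

\section{Raising the dimension}\label{raising}
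\subsection{An auxiliary manifold}
We define a subgroup $K\subset G$ and a $K$-manifold $\Phi$ as follows.
\begin{itemize}
\item[---]
If $m$ is odd, $K$ is trivial and $\Phi:=\Pj^1$.
\item[---]
If $m$ is even, $K$ has order $2$ and $\Phi$ is the flag threefold
$$\Phi:=\left\{(x,y)\in\Pj^2\times\Pj^2\ \middle|\ x_0y_0+x_1y_1+x_2y_2=0\right\},$$
on which $K$ acts by exchanging $x$ and $y$.
\end{itemize}
Let $F$ be the set of $K$-equivariant maps $G\rightarrow\Phi$, with $G$ acting by translation on the source. It is a product of copies of $\Phi$ indexed by $G/K$. In particular, it is a simply connected projective manifold.
\begin{lemma}\label{auxiliary}
Let $r\geq1$.
\begin{itemize}
\item[(i)]
$H^*(F^r)$ is torsion-free, concentrated in even degrees, and has a homogeneous basis permuted by $G$. If an element of this basis of degree $j>0$ is fixed by a subgroup of prime order $p$, then $j\geq\nu(p)-1$.
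\item[(ii)]
$(F^r)^G\simeq(\Pj^1)^r$. The tangent space of $F^r$ at a fixed point contains every character of $G$ at least $r$ times.
\item[(iii)]
The locus of $F^r$ where the action is not free has codimension at least $r$.
\end{itemize}
\end{lemma}
\begin{proof}
For the flag threefold, let $h_1$ and $h_2$ be the two hyperplane classes. A basis of $H^*(\Phi)$ is given by
$$1,\qquad h_1,\ h_2,\qquad h_1^2,\ h_2^2,\qquad[\pt].$$
It is permuted by $K$, which fixes only $1$ and $[\pt]$. For $\Pj^1$ we take the basis $1,[\pt]$. In both cases, the resulting K\"unneth basis of $H^*(F^r)$ is permuted by $G$.

A subgroup of odd prime order $p$ permutes the factors $\Phi$ of $F^r$ freely. So a basis element different from $1$ which it fixes has at least $p$ factors of positive degree, and $j\geq2p=\nu(p)-1$. The subgroup of order $2$, when it exists, is $K$. It preserves each factor and acts on it by the exchange. So a basis element different from $1$ which it fixes has a factor $[\pt]$, and $j\geq6=\nu(2)-1$. This proves (i).

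The fixed points of $F$ are the constant maps with value in $\Phi^K$. This is $\Pj^1$ if $m$ is odd and a smooth conic if $m$ is even. The tangent space of $\Phi$ at a point of $\Phi^K$ contains all the characters of $K$. The tangent space of $F$ is the coinduced representation, so it contains all the characters of $G$. This proves (ii). In particular $G$ acts faithfully on $F$, which gives (iii).
\end{proof}

\subsection{Effect on the torsion}
\begin{prop}\label{neutral}
Let $Z$ be a connected projective $G$-manifold with torsion-free cohomology, and let $p$ be a prime number. For all $r\geq1$ and $k\leq\nu(p)$, the projection induces an isomorphism:
$$\left(\tors H^k_G(Z)\right)_{(p)}\simeq\left(\tors H^k_G(Z\times F^r)\right)_{(p)}.$$
\end{prop}
\begin{proof}
Let $f_0\in(F^r)^G$. We have:
$$H^k_G(Z\times F^r)=H^k_G(Z)\oplus H^k_G(Z\times F^r,Z\times\{f_0\}).$$
We have to show that the second summand has no $p$-torsion. We use the relative Serre spectral sequence of the projection to $Z_G$, localized at $p$:
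$$E_2^{i,j}=H^i\left(Z_G,H^j(F^r,f_0)\right)_{(p)}\Rightarrow H^{i+j}_G(Z\times F^r,Z\times\{f_0\})_{(p)}.$$
The row $j=0$ vanishes. For $j>0$, by Lemma \ref{auxiliary} (i) and Shapiro's lemma, $E_2^{i,j}$ is a direct sum of groups $H^i_H(Z)_{(p)}$, where $H$ is the stabilizer of a basis element of degree $j$.

Assume that $i+j\leq\nu(p)$. If $p$ does not divide $\#H$, then $H^i_H(Z)_{(p)}=H^i(Z)^H_{(p)}$ is torsion-free. If $p$ divides $\#H$, then $j\geq\nu(p)-1$. So $i\leq1$, and $H^i_H(Z)$ is again torsion-free. Hence $E_2^{i,j}$ is torsion-free for $i+j\leq\nu(p)$.

By the K\"unneth formula, the spectral sequence degenerates after tensoring with $\Q$. So the image of every differential is a torsion group. By induction on the page, all the differentials arriving in total degree at most $\nu(p)$ are zero. Therefore $E_\infty^{i,j}$ is a subgroup of $E_2^{i,j}$ in this range, and it is torsion-free.
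\end{proof}
\begin{cor}\label{thicken}
Let $Z$ be as above, and let $S\rightarrow Z\times F^r$ be a morphism of $G$-varieties. We map $S$ to $Z$ by projection. Then $\tau^k(Z\times F^r,S)\approx_k\tau^k(Z,S)$ for all $k$.
\end{cor}

\section{From marked $G$-manifolds to smooth quotients}\label{quotients}
In this section, $(Z,S)$ is a marked $G$-manifold and $d\geq2$ is an integer. We choose $r>d$ and $f_0\in(F^r)^G$. We set $V:=Z\times F^r$ and we identify $S$ with $S\times\{f_0\}$.

Let $\Sigma\subset V$ be the locus where the action is not free. It contains $S$. Let $N_1\subset N_{S/V}$ be the eigenbundle on which $g$ acts by $\zeta$. By Lemma \ref{auxiliary}, the codimension of $\Sigma$ and the rank of $N_1$ are at least $r$.

\subsection{A toric blow-up along $S$}
We say that a function $f$, defined on a $G$-stable open set, has \emph{weight} $w\in\{1,\ldots,m\}$ if $g^*f=\zeta^wf$. Every point of $S$ has a $G$-stable affine neighbourhood on which the ideal of $S$ is generated by eigenfunctions $x_1,\ldots,x_c$ with independent differentials. Let $w_1,\ldots,w_c$ be their weights. Near this point, we complete them to a system of local coordinates $(s,x)$ by invariant functions $s$. For $j\geq0$, let $I_j$ be the ideal generated by the monomials $x^a$ with $\sum a_iw_i\geq j$.

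The ideal $I_j$ does not depend on the choice of the $x_i$. Indeed, let $f$ be a function of weight $w$ which vanishes on $S$. In its Taylor expansion, every monomial $x^a$ satisfies $\sum a_iw_i>0$ and $\sum a_iw_i\equiv w\bmod m$. Hence $\sum a_iw_i\geq w$, that is $f\in I_w$. So the $I_j$ glue to $G$-stable ideal sheaves, which are trivial outside $S$. We define:
$$\beta:V':=\mathrm{Proj}_V\Big(\bigoplus_{j\geq0}I_j\Big)\rightarrow V.$$
The variety $V'$ is projective and $\beta$ is equivariant. Locally analytically along $S$, the map $\beta$ is the product of $S$ with the toric blow-up of $\C^c$ given by the ray $(w_1,\ldots,w_c)$. Its fibres over $S$ are the weighted projective spaces $\Pj(w_1,\ldots,w_c)$.

Let $D^\circ\subset\beta^{-1}(S)$ be the open subset where some homogeneous coordinate of weight $1$ does not vanish. We set:
$$V^\circ:=(V\smallsetminus\Sigma)\cup D^\circ\subset V'.$$
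\begin{lemma}\label{chart}
\leavevmode
\begin{itemize}
\item[(i)]
$V^\circ$ is a smooth open subset of $V'$, whose complement has codimension at least $r$.
\item[(ii)]
$D^\circ$ is a smooth divisor of $V^\circ$ fixed pointwise by $G$, and $G$ acts freely on $V^\circ\smallsetminus D^\circ$.
\item[(iii)]
There is a homotopy equivalence $D^\circ\rightarrow\Pj(N_1)$ over $S$. The normal bundle of $D^\circ$ is equivariantly isomorphic to the pull-back of $\mathcal{O}(-1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume that $w_1=1$. The corresponding chart of $V'$ is smooth, with coordinates $(s,u,y_2,\ldots,y_c)$ such that:
$$x_1=u,\qquad x_i=u^{w_i}y_i\quad(i\geq2).$$
The exceptional divisor is $\{u=0\}$. The element $g$ multiplies $u$ by $\zeta$ and preserves the other coordinates. So the action is free on $\{u\neq0\}$ and the chart is contained in $V^\circ$. These charts cover $D^\circ$. Hence $V^\circ$ is smooth and open, and (ii) holds. The complement of $V^\circ$ is the union of $\Sigma\smallsetminus S$ and of the locus of $\beta^{-1}(S)$ where all the coordinates of weight $1$ vanish. Both have codimension at least $r$. This proves (i).

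We have $I_1/I_2=N_1^\vee$. In the chart, $I_1$ generates the ideal $(u)$ and $I_2$ maps into $(u^2)$. So the conormal bundle of $D^\circ$ is an equivariant quotient of $\beta^*N_1^\vee$. This defines a morphism $D^\circ\rightarrow\Pj(N_1)$ which pulls $\mathcal{O}(-1)$ back to the normal bundle. In the chart, it forgets the $y_i$ with $w_i>1$. Thus it is a locally trivial fibration in affine spaces, and (iii) follows.
\end{proof}

\subsection{Cohomology of the blow-up}
We set $X^\circ:=V^\circ/G$.
\begin{prop}\label{open}
The group $H^*(D^\circ)$ is torsion-free. Moreover, for all $k\leq d$:
\begin{itemize}
\item[(i)]
$H^k(V^\circ)\simeq H^k(V)\oplus H^{k-2}(D^\circ)$, and this group is torsion-free,
\item[(ii)]
$\tors H^k(X^\circ)\approx_k\tau^k(Z,S)$.
\end{itemize}
\end{prop}
\begin{proof}
The first statement follows from Lemma \ref{chart} (iii), because $H^*(S)$ is torsion-free. Since $d\leq2r-2$, Lemma \ref{gysin} applies to $V^\circ\rightarrow V$ and gives (i).

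By the same lemma, a class of $H^k_G(V^\circ)$ is uniquely of the form $\beta^*x+i_*y$, with $x\in H^k_G(V)$ and $y\in H^{k-2}_G(D^\circ)$. Its restriction to $D^\circ$ is:
$$x_{|S}+ey\in H^k_G(D^\circ)=H^k_G(\Pj(N_1)).$$
By (\ref{bundle}), this is zero if and only if $x_{|S}=0$ and $y=0$. Hence $\tau^k(V^\circ,D^\circ)\simeq\tau^k(V,S)$. The left-hand side is $\tors H^k(X^\circ)$ by Proposition \ref{cover}. We conclude with Corollary \ref{thicken}.
\end{proof}

\subsection{The realization theorem}
\begin{thm}\label{realization}
Let $(Z,S)$ be a marked $G$-manifold and $d\geq2$. There exists a marked $G$-manifold $(Y,D)$ of dimension $d$ such that $X:=Y/G$ is smooth and:
\begin{itemize}
\item[(i)]
$\tau^k(Y,D)\simeq T^k(X)$ for all $k$,
\item[(ii)]
$\tau^k(Y,D)\approx_k\tau^k(Z,S)$ for all $k\leq d$,
\item[(iii)]
$\tau^{d+1}(Y,D)\simeq\tau^d(Y,D)$,
\item[(iv)]
$H^1(Y)\simeq H^1(Z)$ as $G$-modules, and $Y$ is simply connected if $Z$ is.
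\end{itemize}
\end{thm}
\begin{proof}
We embed the projective variety $V'/G$ in some $\Pj^M$. Let $L$ be a general linear subspace of codimension $\dim V-d$. Since $r>d$, Lemma \ref{chart} (i) shows that $X:=L\cap(V'/G)$ is contained in $X^\circ$. Let $Y$ and $D$ be the preimages of $L$ in $V^\circ$ and $D^\circ$. They are projective, and $X=Y/G$.

Theorem \ref{lefschetz} applies to $X^\circ$, to $V^\circ$ and to each component of $D^\circ$. So $Y$ is a connected manifold of dimension $d$, and $D$ is a non-empty smooth divisor of $Y$. By (\ref{leftors}) and Proposition \ref{open}, the group $H^k(Y)$ is torsion-free for $k\leq d$ and $H^k(D)$ is torsion-free for $k\leq d-1$. By (\ref{duality}), both are then torsion-free in all degrees. Hence $(Y,D)$ is marked.

By Lemma \ref{chart} (ii), we can apply Proposition \ref{cover} to $(Y,D)$. This gives (i). Statement (ii) follows from (i), from (\ref{leftors}) for $X\subset X^\circ$ and from Proposition \ref{open} (ii). Statement (iii) follows from (i) and from (\ref{duality}) for $X$.

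Since $d\geq2$, the equivariant maps $Y\rightarrow V^\circ\rightarrow V\rightarrow Z$ induce isomorphisms on $H^1$. Finally, $\pi_1(Y)=\pi_1(V^\circ)$ is a quotient of $\pi_1(V\smallsetminus\Sigma)=\pi_1(V)=\pi_1(Z)$. This proves (iv).
\end{proof}

\section{Adding torsion in a given degree}\label{adding}
In Sections \ref{deg2} and \ref{deg3}, $A$ is a finite abelian group killed by $m$.

\subsection{Torsion in degree two}\label{deg2}
\begin{prop}\label{curve}
There exists a marked $G$-manifold $(C,S)$ such that:
$$\tau^2(C,S)\simeq A,\qquad\tau^3(C,S)=0,\qquad H^1(C)^G=0.$$
\end{prop}
\begin{proof}
We write $A=\bigoplus_{i=1}^s\Z/a_i\Z$ and we choose $g_i\in G$ of order $a_i$. Let $l\geq1$ be such that $g_1\cdots g_s\,g^{l+1}=1$. By the Riemann existence theorem, there is a connected $G$-cover $C\rightarrow\Pj^1$ with monodromy $g_i$ at points $x_1,\ldots,x_s$, with monodromy $g$ at points $y_0,\ldots,y_l$, and unramified elsewhere. Since $C/G=\Pj^1$, we have $H^1(C)^G=0$. Let $S$ be the set of the fixed points lying over $y_1,\ldots,y_l$.

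Let $P$ be the set of all the $x_i$ and $y_j$, and let $R$ be its preimage in $C$. We have $H^3_G(C,R)=H^3(\Pj^1,P)=0$. Moreover $H^3_G(R)=0$, because a cyclic group has no integral cohomology in odd degrees. Hence $H^3_G(C)=0$.

The group $H_1(C_G)$ is the abelianized orbifold fundamental group of $C/G$. It has generators $\gamma_1,\ldots,\gamma_s,\delta_0,\ldots,\delta_l$ and relations:
$$a_i\gamma_i=0,\qquad m\delta_j=0,\qquad\sum_i\gamma_i+\sum_j\delta_j=0.$$
It is finite, so $\tors H^2_G(C)=\Hom(H_1(C_G),\Q/\Z)$. A character restricts to zero at the point over $y_j$ if and only if it kills $\delta_j$. Thus $\tau^2(C,S)$ is dual to $H_1(C_G)/\left\langle\delta_1,\ldots,\delta_l\right\rangle$. Eliminating $\delta_0$ and using that the $a_i$ divide $m$, we see that this quotient is $A$.
\end{proof}

\subsection{Torsion in degree three}\label{deg3}
Let $B\subset\Pj^3$ be the Fermat surface $x_0^m+x_1^m+x_2^m+x_3^m=0$, on which $g$ acts by multiplying $x_0$ by $\zeta$. The fixed locus is the smooth curve $\Gamma:=B\cap\{x_0=0\}$, and the action is free elsewhere. We set:
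$$M:=H^2(B),\qquad Q:=H^1(\Gamma)\simeq\Z^{(m-1)(m-2)}.$$
\begin{lemma}\label{fermat}
\leavevmode
\begin{itemize}
\item[(i)]
We have $H^3_G(B)=H^1(G,M)$, and the restriction $H^3_G(B)\rightarrow H^3_G(\Gamma)=(Q/mQ)\,t$ is an isomorphism.
\item[(ii)]
There is an exact sequence of $\Z[G]$-modules $0\rightarrow M\rightarrow P\rightarrow Q\rightarrow0$, with $P$ projective of finite rank.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H\subset G$ be a subgroup of order $h\geq2$. The spectral sequence $H^i(H,H^j(B))\Rightarrow H_H^{i+j}(B)$ has only the rows $j=0,2,4$. Since there is a fixed point, no differential hits the row $0$. The equivariant class of this point lifts the generator of $H^4(B)$, so no differential leaves the row $4$. Hence the spectral sequence degenerates. In particular $H^3_H(B)=H^1(H,M)$.

The smooth surface $B/H$ is simply connected by Armstrong's theorem, so $H^3(B/H)=0$. Proposition \ref{cover} (i), applied to $H$ in degree $3$, then shows that the restriction to $\Gamma$ gives an isomorphism:
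\begin{equation}\label{H1}
H^1(H,M)\simeq Q/hQ.
\end{equation}
This proves (i). Since $t$ restricts to a generator of $H^2(BH)$, the restriction from $G$ to $H$ corresponds under (\ref{H1}) to the reduction $Q/mQ\rightarrow Q/hQ$.

In degree $4$, Proposition \ref{cover} (i) shows that $H^4(B/H)$ has index $\#H^4_H(\Gamma)=h^2$ in $H^4_H(B)$. On the other hand, the map $H^4_H(B)\rightarrow H^4(B)$ is surjective with a kernel of order $h\cdot\#H^2(H,M)$, and it embeds $H^4(B/H)$ as a subgroup of index $h$. Comparing the two computations, we obtain:
\begin{equation}\label{H2}
\widehat{H}^0(H,M)\simeq H^2(H,M)=0,
\end{equation}
where $\widehat{H}$ denotes Tate cohomology.

We have $\Ext^1_{\Z[G]}(Q,M)=\Hom(Q,H^1(G,M))$. Let $P$ be the extension given by the reduction $Q\rightarrow Q/mQ$. By (\ref{H2}), for every $H$ we have an exact sequence:
$$0\rightarrow\widehat{H}^0(H,P)\rightarrow Q/hQ\rightarrow H^1(H,M)\rightarrow H^1(H,P)\rightarrow0.$$
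The middle map is an isomorphism by (\ref{H1}). By periodicity, all the Tate cohomology groups of $P$ vanish for all subgroups of $G$. A $\Z$-free $G$-module with this property is projective \cite[Chapter~VI, Theorem~8.10]{Brown}.
\end{proof}
\begin{prop}\label{three}
Let $(Z,S)$ be a marked $G$-manifold with $H^1(Z)^G=0$. Assume that $A$ can be generated by $(m-1)(m-2)$ elements. Then there exists a marked $G$-manifold $(Z',S')$ such that $\pi_1(Z')\simeq\pi_1(Z)$ and:
$$\tau^2(Z',S')\simeq\tau^2(Z,S),\qquad\tau^3(Z',S')\simeq\tau^3(Z,S)\oplus A,\qquad\tau^4(Z',S')\simeq\tau^4(Z,S).$$
\end{prop}
\subsubsection*{Outline of the proof}
Up to degree $4$, the product with $B$ adds to the equivariant cohomology only the torsion group $H^1(\Gamma,\Z/m\Z)$, in degree $3$. We then mark an unramified cover of $\Gamma$, on which exactly a subgroup isomorphic to $A$ vanishes.
\begin{proof}
Let $z_0\in S$ and $b_0\in\Gamma$. We have $H^k_G(Z\times B)=H^k_G(Z)\oplus R^k$, with:
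$$R^k:=H^k_G(Z\times B,Z\times\{b_0\}).$$
The relative Serre spectral sequence of the projection to $Z_G$ has only the rows $2$ and $4$. It gives $R^2=M^G$, $R^3=H^1(Z_G,M)$ and an exact sequence:
$$0\rightarrow H^2(Z_G,M)\rightarrow R^4\rightarrow\Z.$$
Lemma \ref{fermat} (ii) provides the exact sequence:
$$P^G\rightarrow Q\rightarrow H^1(Z_G,M)\rightarrow H^1(Z_G,P)\rightarrow H^1_G(Z)\otimes Q\rightarrow H^2(Z_G,M)\rightarrow H^2(Z_G,P).$$
The group $H^i(Z_G,P)$ is a direct summand of a sum of copies of $H^i(Z_G,\Z[G])=H^i(Z)$, so it is torsion-free. The group $H^1_G(Z)$ is torsion-free and has the same rank as $H^1(Z)^G$, so it vanishes. Therefore $H^2(Z_G,M)$ is torsion-free. Hence $R^2$ and $R^4$ are torsion-free.

The same sequence shows that $\tors R^3$ is the cokernel of $P^G\rightarrow Q$, which is $H^1(G,M)$. This description is compatible with the restriction to $z_0$. So by Lemma \ref{fermat} (i), the restriction to $\{z_0\}\times\Gamma$ gives an isomorphism:
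\begin{equation}\label{R3}
\tors R^3\simeq H^3_G(\Gamma)=H^1(\Gamma,\Z/m\Z)\,t.
\end{equation}

By assumption, $A$ is a quotient of $H_1(\Gamma)$. Let $\Gamma'\rightarrow\Gamma$ be the corresponding connected unramified cover, endowed with the trivial action of $G$. The kernel of $H^1(\Gamma,\Z/m\Z)\rightarrow H^1(\Gamma',\Z/m\Z)$ is $\Hom(A,\Z/m\Z)\simeq A$. We consider:
$$S':=(S\times\{b_0\})\sqcup(\{z_0\}\times\Gamma')\rightarrow Z\times B.$$
Let $x\in H^k_G(Z)$ and $y\in R^k$. The class $x+y$ vanishes on $S\times\{b_0\}$ if and only if $x_{|S}=0$. In this case $x$ vanishes at $z_0$, so the restriction of $x+y$ to $\{z_0\}\times\Gamma'$ is that of $y$. By (\ref{R3}), the groups $\tau^k(Z\times B,S')$ for $k=2,3,4$ are those of the statement.

It remains to turn $S'$ into a subvariety. For $r$ large, there is a closed embedding of the curve $\Gamma'$ in $(\Pj^1)^r=(F^r)^G$. Let $f_0$ be a point of $(F^r)^G$ outside its image. We map $S\times\{b_0\}$ to $f_0$. This gives a closed embedding of $S'$ in the fixed locus of $Z':=Z\times B\times F^r$. The pair $(Z',S')$ is marked, and we conclude with Corollary \ref{thicken}.
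\end{proof}

\subsection{Torsion in higher degrees}
\begin{prop}\label{shift}
Let $(Z,S)$ and $(Y,T)$ be marked $G$-manifolds and let $r\geq2$. There exists a marked $G$-manifold $(Z',S')$ such that $\pi_1(Z')\simeq\pi_1(Z)$ and, for all $k\leq2r-2$:
$$\tau^k(Z',S')\approx_k\tau^k(Z,S)\oplus\bigoplus_{j\geq1}\tau^{k-2j}(Y,T).$$
\end{prop}
\begin{proof}
We embed $Y$ equivariantly in $\Pj(W)$, for a representation $W$ of $G$. We set $V:=Z\times F^{q}$ with $q:=\dim W+r$. Let $f_0\neq f_1$ be two fixed points of $F^q$. We identify $S$ with $S\times\{f_0\}$, and we set $v:=(z_0,f_1)$ with $z_0\in S$. By Lemma \ref{auxiliary} (ii), the point $v$ is joined to $S$ by a path in $V^G$. So:
$$\tau^k(V,S\sqcup\{v\})=\tau^k(V,S).$$
By the same lemma, $T_vV\simeq W\oplus W'$, where $W'$ contains every character at least $r$ times.

Let $\beta:V_1\rightarrow V$ be the blow-up at $v$, and let $S_1:=S\sqcup\Pj((W')^G)$. By Proposition \ref{blowup}, the pair $(V_1,S_1)$ is marked and, for $k\leq2r-2$:
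$$\tau^k(V_1,S_1)=\beta^*\tau^k(V,S\sqcup\{v\})\simeq\tau^k(V,S).$$
In particular, the classes of $\tau^k(V_1,S_1)$ vanish on the whole exceptional divisor $\Pj(T_vV)$.

We now view $Y$ as a submanifold of $\Pj(W)\subset\Pj(T_vV)\subset V_1$. It is disjoint from $S_1$, and by the previous observation:
$$\tau^k(V_1,S_1\sqcup T)=\tau^k(V_1,S_1).$$
A point of $T$ is a $G$-stable line $\ell\subset W$. At this point, the normal space of $Y$ in $V_1$ contains $\Hom(\ell,W')$, whose invariant part has dimension at least $r$. So we can apply Proposition \ref{blowup} to the blow-up of $V_1$ along $Y$, taking for $N'$ the invariant part of $N_{Y/V_1}|_T$. We obtain a marked $G$-manifold $(Z',S')$ with:
$$\tau^k(Z',S')\simeq\tau^k(V,S)\oplus\bigoplus_{j\geq1}\tau^{k-2j}(Y,T).$$
We conclude with Corollary \ref{thicken}. The product with $F^q$ and the two blow-ups do not change the fundamental group.
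\end{proof}

\subsection{Proof of the main theorem}
Let $n\geq2$ and $A_2,\ldots,A_n$ be as in Theorem \ref{main}. If all the $A_k$ vanish, we take $X=\Pj^n$. Otherwise, we take for $m$ a power of $\prod_k\#A_k$, large enough for each $A_k$ to be generated by $(m-1)(m-2)$ elements. We always apply Proposition \ref{shift} with $2r-2\geq n+1$.
\begin{lemma}\label{block}
Let $A$ be one of the groups $A_2,\ldots,A_n$ and let $2\leq k\leq n$. There exists a marked $G$-manifold $(Y_k,T_k)$ such that $\tau^k(Y_k,T_k)\approx_kA$, and $\tau^j(Y_k,T_k)\approx_j0$ for $j<k$ and for $j=k+1$.
\end{lemma}
\begin{proof}
For $k=2$, this is Proposition \ref{curve}. For $k=3$, we apply Proposition \ref{three} to $(\pt,\pt)$. For $k\geq4$, we argue by induction and apply Proposition \ref{shift} to $(\pt,\pt)$ and $(Y_{k-2},T_{k-2})$.
\end{proof}
\begin{lemma}\label{induction}
For all $2\leq k\leq n$, there exists a marked $G$-manifold $(Z_k,S_k)$ such that:
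\begin{itemize}
\item[(i)]
$\tau^j(Z_k,S_k)\approx_jA_j$ for all $2\leq j\leq k$,
\item[(ii)]
$\tau^{k+1}(Z_k,S_k)\approx_{k+1}0$,
\item[(iii)]
$Z_k$ is simply connected if $A_2=0$.
\end{itemize}
\end{lemma}
\begin{proof}
For $k=2$, we take $(\pt,\pt)$ if $A_2=0$, and the pair given by Proposition \ref{curve} otherwise. In both cases $H^1(Z_2)^G=0$.

Assume that $(Z_k,S_k)$ has been constructed for some $k<n$. Let $(Y,D)$ be obtained from it by Theorem \ref{realization} with $d=k+1$. By statements (ii) and (iii) of that theorem:
$$\tau^j(Y,D)\approx_jA_j\quad(2\leq j\leq k),\qquad\tau^{k+1}(Y,D)\approx_{k+1}0,\qquad\tau^{k+2}(Y,D)\approx_{k+2}0.$$

If $k=2$, then $H^1(Y)^G=0$ by Theorem \ref{realization} (iv). We obtain $(Z_3,S_3)$ by applying Proposition \ref{three} to $(Y,D)$ and $A_3$.

If $k\geq3$, let $(Y_{k-1},T_{k-1})$ be given by Lemma \ref{block} for the group $A_{k+1}$. We obtain $(Z_{k+1},S_{k+1})$ by applying Proposition \ref{shift} to $(Y,D)$ and $(Y_{k-1},T_{k-1})$. Indeed, the group added in degree $j$ is $\bigoplus_{i\geq1}\tau^{j-2i}(Y_{k-1},T_{k-1})$. Up to $\approx_j$, it is $A_{k+1}$ for $j=k+1$, and it is zero for $j\leq k$ and for $j=k+2$.

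All these operations preserve simple connectedness, which gives (iii).
\end{proof}
\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{realization} to $(Z_n,S_n)$ with $d=n$. We obtain a marked $G$-manifold $(Y,D)$ and a connected projective $n$-fold $X=Y/G$ such that:
$$T^k(X)\simeq\tau^k(Y,D)\approx_kA_k,\qquad2\leq k\leq n.$$
This is statement (i). By Theorem \ref{realization} (i) and Remark \ref{killed}, all the torsion of $H^*(X)$ is killed by $m$. This gives (ii), by the choice of $m$. If $A_2=0$, then $Y$ is simply connected and $G$ has a fixed point on $Y$. So $X$ is simply connected by Armstrong's theorem.
\end{proof}

\section{Examples of applications}\label{applications}
\subsection{Torsion in a single pair of degrees}
\begin{cor}\label{single}
Let $2\leq k\leq n$. Let $A$ be a finite abelian group such that $n\leq\nu(p)$ for every prime $p$ dividing its order. There exists a projective $n$-fold $X$ such that:
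\begin{itemize}
\item[(i)]
$T^k(X)\simeq T^{2n+1-k}(X)\simeq A$, and all the other cohomology groups are torsion-free,
\item[(ii)]
every class of positive even degree annihilates the torsion of $H^*(X)$.
\end{itemize}
\end{cor}
\begin{proof}
Statement (i) is Theorem \ref{main} with $A_k=A$ and $A_j=0$ for $j\neq k$. Statement (ii) follows, since $k$ and $2n+1-k$ have different parities.
\end{proof}
\begin{ex}
There is a sevenfold whose only torsion groups are $T^2\simeq T^{13}\simeq\Z/2\Z$. There is also a simply connected sevenfold whose only torsion groups are $T^3\simeq T^{12}\simeq\Z/2\Z$. In contrast, by (\ref{GS}), a Godeaux--Serre sevenfold with $T^2\neq0$ also has torsion in degrees $4$ and $6$.
\end{ex}

\subsection{Betti numbers modulo $p$}
For a projective $n$-fold $X$, we set:
$$\delta_k(X):=\dim H^k(X,\F)-\dim H^k(X,\Q).$$
\begin{cor}
Let $p$ be a prime number and $2\leq n\leq\nu(p)$. A sequence of integers $(\delta_0,\ldots,\delta_{2n})$ is of the form $(\delta_0(X),\ldots,\delta_{2n}(X))$ for a connected projective $n$-fold $X$ if and only if:
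\begin{itemize}
\item[(i)]
$\delta_0=0$ and $\delta_k=\delta_{2n-k}$ for all $k$,
\item[(ii)]
$\sum_{i=0}^k(-1)^{k-i}\delta_i\geq0$ for all $0\leq k\leq 2n$, with equality for $k=2n$.
\end{itemize}
\end{cor}
\begin{proof}
Given $X$, let $t_k:=\dim_{\F}T^k(X)\otimes\F$. The universal coefficient theorem gives $\delta_k(X)=t_k+t_{k+1}$. So the sum in (ii) is $t_{k+1}$, and the conditions follow from (\ref{duality}).

Conversely, we set $t_0:=0$ and we define $t_{k+1}$ as the sum in (ii). Then $t_k\geq0$, $t_1=t_{2n+1}=0$ and $\delta_k=t_k+t_{k+1}$. By (i) and induction on $k$, we have $t_k=t_{2n+1-k}$. We apply Theorem \ref{main} to the groups $A_k=(\Z/p\Z)^{t_k}$.
\end{proof}

\subsection{The remaining cases}\label{remaining}
The bound $\nu(p)$ enters the proof only through Lemma \ref{auxiliary} (i), and it cannot be improved for our manifold $F$. For $p$ odd, the product of the $p$ conjugates of a hyperplane class is a basis element of degree $2p$ fixed by the subgroup of order $p$. For $p=2$, the flag threefold avoids this element thanks to the relation $h_1h_2=h_1^2+h_2^2$, but its point class is a fixed basis element of degree $6$. We do not know whether the restriction on the primes reflects a true obstruction. The simplest test is the following.
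\begin{quest}
Is there a projective manifold of dimension $8$ whose only torsion groups are $T^2\simeq T^{15}\simeq\Z/2\Z$?
\end{quest}

\end{document}
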